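\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor1}{Theorem}
\newtheorem{prop1}[theor1]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{asn}{Assumption (H)}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lb}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Ms}{\mathbb M^{\operatorname{sym}}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
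\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Dynamical homogenization near close packing]{Dynamical homogenization of random suspensions near close packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive a macroscopic evolution law for a dense random suspension of rigid spheres that move in a 3D Stokes fluid, with all hydrodynamic interactions and with no regularization of near contacts. The suspension is a random perturbation of the face-centered cubic packing, and its gaps are small enough for lubrication to dominate the Darcy drag. Convergence holds on every bounded time interval, including after macroscopic jamming, and it only requires a logarithmic moment of the initial gaps. The limiting law is nonlinear and is governed by an effective relative entropy. We also show that the inverse moment bounds used in the static theory can be destroyed by the flow in finite time.

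\bigskip\noindent
{\sc MSC-class:} 35R60, 76M50, 76T20, 76D07, 76D08.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Take a large number of rigid spheres immersed in a Stokes fluid. If their positions are prescribed and form a stationary ergodic ensemble, the mixture responds on large scales as a fluid with an effective viscosity. This was proved by Duerinckx and Gloria~\cite{DG-cor} for uniformly separated particles. Duerinckx~\cite{D} replaced separation by inverse moments of the gap $\rho$ between neighbors: in 3D, slightly more than $\E[\rho^{-1}]<\infty$ for the construction of correctors, and a moment of order $\frac32$ for homogenization. Criteria based on clusters and networks are given in~\cite{DG-perc,GG}.

All these results describe a single instant. The particles are however carried by the flow, and it is the flow that decides how small the gaps are~\cite{BG,BM}. The underlying question is thus whether some control of the gaps survives the evolution, uniformly in the number of particles, and whether it suffices to derive a macroscopic law. This is known at vanishing volume fraction, where separation can be propagated~\cite{Hofer,Mech,HoSch}. For dense suspensions, there are formal expansions for locally periodic arrays~\cite{LSP}, static asymptotics near close packing~\cite{FA,NK,BBP}, and continuum limits for one-dimensional chains in which the fluid is replaced by a pairwise lubrication force~\cite{LM,LMPZ}. We are not aware of a result for the Stokes evolution of a dense random suspension.

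\medskip
We answer this question for suspensions close to the face-centered cubic packing, with stationary ergodic radii and initial positions. Let $\e$ be the ratio of the particle size to the sample size, and let $\delta$ be the ratio of a typical gap to the particle size. For $\delta\ll\e^2$, we show that the rescaled displacement of the spheres under a force $f$ converges, for all times, to the variational solution of
\begin{equation}\label{eq:formal}
-\Div\big(\partial_t\nabla\bar\Phi(\D(\bar w))\big)=f,\qquad\bar w|_{t=0}=0,
\end{equation}
where the convex function $\bar\Phi$ is given by a cell formula. Formally, this is a viscous law with a strain-dependent viscosity proportional to $\delta^{-1}\nabla^2\bar\Phi$, and the suspension jams when the strain reaches the boundary of the domain of $\bar\Phi$. We also identify the distribution of the gaps at each time and place. In place of separation, we only assume that the logarithm of the initial gaps is square integrable, and we propagate a first logarithmic moment. The result cannot be obtained by checking the conditions of~\cite{D} at each time: in an explicit example, the rescaled gaps are initially bounded below, while at time $1$ their first inverse moment diverges and part of the load is carried by a vanishing fraction of the contacts.

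The scope of the result is limited in two ways. First, strains are of order $\delta$: gaps change by arbitrarily large factors, but the spheres keep their neighbors. Second, the lattice structure is used in an essential way. The exponent in the condition $\delta\ll\e^2$ is sharp for the validity of~\eqref{eq:formal}. For $\delta\simeq\e^2$ we expect a coupling with Darcy's law as in~\cite{McK}, but we do not prove this, and fixed $\delta$ and amorphous packings are not treated.

\medskip
Our starting point is that the squeezing force between two spheres, which is proportional to $\dot\rho/\rho$, is a time derivative. This classical fact underlies the gluey particle model~\cite{Maury} and the proofs of the absence of collisions~\cite{HT,HS}. Integrating the force balance in time, we deduce that the gaps at time $t$ almost minimize a relative entropy with respect to the initial gaps. The instantaneous viscosity, which we cannot control, then disappears from the problem. Two difficulties arise.
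\begin{enumerate}[---]
\item Contact directions rotate, and we have no bound on the contact forces, but only on their time integrals. Oscillating forces on oscillating contacts could therefore produce a net effect. We rule this out by using test velocities that rotate with each particle: the remaining error is controlled by the logarithmic resistance to rolling and sliding.
\smallskip\item The entropy is an unbounded functional of a symmetric gradient, with $\Ld\log\Ld$ growth. The results of~\cite{DG-unb,RS} for unbounded vectorial functionals require growth of order $p>d-1$ or a structure that permits truncations. We use instead the non-overlapping constraint, which yields a mean-value inequality and makes correctors sublinear in $\Ld^\infty$.
\end{enumerate}

\medskip
We end this introduction with the formulation of the model, in microscopic units. Let
\[\Lb:=\big\{\tfrac1{\sqrt2}k:k\in\Z^3,\ k_1+k_2+k_3\text{ even}\big\}\]
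be the face-centered cubic lattice, which has minimal distance $1$ and density $\sqrt2$. To each $x\in\Lb$ we attach a ball $I_x$ with radius and center
\begin{equation}\label{eq:balls}
a_x=\tfrac12-\delta s_x,\qquad X_x(t)=x+\delta w_x(t).
\end{equation}
Let $U\subset\R^3$ be a bounded convex open set containing the origin. The balls with index in $\Lambda_\e:=\Lb\cap\frac1\e U$ are free. The other ones are held fixed with $w_x=0$, and they form a rough permeable container. Given a continuous force field $f:\R^+\times\overline U\to\R^3$, the fluid velocity $u\in H^1(\R^3)^3$, the pressure $S$, and the angular velocities $\omega_x$ satisfy
\begin{equation}\label{eq:stokes}
\left\{\begin{array}{ll}
-\triangle u+\nabla S=0,\quad\Div(u)=0,&\text{in $\R^3\setminus\bigcup_xI_x$},\\
u=\dot X_x+\omega_x\times(\cdot-X_x),&\text{in $I_x$, $x\in\Lb$},\\
\int_{\partial I_x}\sigma(u,S)\nu+\e f(t,\e x)=0,&x\in\Lambda_\e,\\
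\int_{\partial I_x}(\cdot-X_x)\times\sigma(u,S)\nu=0,&x\in\Lambda_\e,
\end{array}\right.
\end{equation}
with $\dot X_x=\omega_x=0$ for $x\notin\Lambda_\e$. Here $\sigma(u,S)=2\D(u)-S\operatorname{Id}$ and $\nu$ is the outer normal of the ball. We call a field \emph{admissible} if it belongs to $H^1(\R^3)^3$, is divergence-free, vanishes on the fixed balls, and is a rigid motion on each free ball. The weak form of~\eqref{eq:stokes} is that $u$ is admissible and
\begin{equation}\label{eq:weak}
\int_{\R^3}\nabla u:\nabla u'=\sum_{x\in\Lambda_\e}\e f(t,\e x)\cdot u'(X_x)\qquad\text{for all admissible $u'$.}
\end{equation}
This is a finite system of ODEs for the centers. Its right-hand side is smooth in the positions as long as the closed balls are disjoint.

\subsection*{Notation}
\begin{enumerate}[\quad$\bullet$]
\item $\Nc$ is the set of the six unit vectors $\frac1{\sqrt2}(e_i\pm e_j)$, $i<j$. An edge is a pair $e=(x,n)\in\Lb\times\Nc$, with endpoints $x$ and $y=x+n$. Unless otherwise stated, sums run over $x\in\Lambda_\e$ and over edges with at least one endpoint in $\Lambda_\e$.
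\item For $v:\Lb\to\R^3$ we set $\nabla_ev:=v_y-v_x$ and $\D_ev:=n\cdot\nabla_ev$, as well as
\[\|v\|_\e:=\e\max_x|v_x|+\e^3\sum_e|\!\D_ev|.\]
\item The gap, the rescaled gap, and the contact direction are
\[\rho_e:=|X_y-X_x|-a_x-a_y,\qquad g_e:=\tfrac1\delta\rho_e,\qquad\nu_e:=\tfrac{X_y-X_x}{|X_y-X_x|}.\]
The linearized gap is $\ell_e(w):=s_e+\D_ew$, where $s_e:=s_x+s_y$.
\item $\D(v)$ is the symmetric gradient of a vector field and $\Ms$ is the set of symmetric matrices. For $E\in\Ms$ we set $[E]_n:=n\cdot En$. The six numbers $[E]_n$ determine $E$.
\item For $a\ge0$ and $b>0$ we set $\Phi(a|b):=a\log\frac ab-a+b\ge0$, and $\Phi(a|b):=\infty$ for $a<0$.
\item We set $c_0:=\frac{3\pi}8$ and $F(t,\cdot):=\int_0^tf(t',\cdot)\,dt'$. Constants in $\lesssim$ and $O(\cdot)$ may depend on $U$ and on the parameters $K,T$ below, but not on $\e,\delta$.
\end{enumerate}

\section{Main results}

\subsection{Assumptions}
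Let $\{\tau_x\}_{x\in\Lb}$ be an ergodic measure-preserving action of $\Lb$ on a probability space $(\Omega,\mathbb P)$. A random variable $s$ is identified with the field $s_x=s\circ\tau_x$, and a family $(q_n)_{n\in\Nc}$ with the field $q_{(x,n)}=q_n\circ\tau_x$.

\begin{asn}
The random variables $s\in\R$ and $\xi\in\R^3$ satisfy $1\le s\le K$ and $|\xi|\le K$ for some constant $K$. The gaps $\gamma_e:=\ell_e(\xi)$ are almost surely positive and
\[\E\big[|\!\log\gamma_n|^2\big]<\infty\qquad\text{for all $n\in\Nc$.}\]
\end{asn}

No mixing is assumed, and all inverse moments of $\gamma$ may be infinite. Identical spheres correspond to $s\equiv1$. To fit the configuration in the container, we take as initial condition
\begin{equation}\label{eq:init}
w_x(0)=\beta_x\xi_x,\qquad\beta_x:=1-\exp\big(-\tfrac1{2K}\dist(x,\Lb\setminus\Lambda_\e)\big).
\end{equation}

\subsection{Construction of correctors}
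Let $\Pc$ be the closure in $\Ld^1(\Omega)^\Nc$ of the set of strains $\D\phi:=(n\cdot(\phi\circ\tau_n-\phi))_n$ with $\phi\in\Ld^\infty(\Omega)^3$. Its annihilator is the space of bounded self-stresses,
\[\Sc:=\Big\{q\in\Ld^\infty(\Omega)^\Nc:\textstyle\sum_n(q_n-q_n\circ\tau_{-n})\,n=0\Big\}.\]
For $E\in\Ms$, the gap fields with mean strain $E$ form the set
\[\Gc(E):=\big\{g\in\Ld^1(\Omega)^\Nc:g\ge0,\ g-\gamma-[E]\in\Pc\big\},\]
and we define the effective entropy by
\begin{equation}\label{eq:cell}
\bar\Phi(E):=\inf_{g\in\Gc(E)}\Hc(g),\qquad\Hc(g):=c_0\sum_{n\in\Nc}\E\big[\Phi(g_n|\gamma_n)\big].
\end{equation}

\begin{theor1}[Correctors]\label{th:cor}
Under Assumption~{\rm(H)}, the following hold.
\begin{enumerate}[\rm(i)]
\item The function $\bar\Phi:\Ms\to[0,\infty]$ is convex, has compact sublevel sets, and is strictly convex on its domain. It vanishes at $0$, it is finite if $\min_n[E]_n\ge-2$, and it is infinite if $\min_n[E]_n<-2\E[s]$.
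\item We have $\bar\Phi=\sup_{q\in\Sc}A_q$, where
\[A_q(E):=c_0\sum_n\E\big[q_n[E]_n-\gamma_n(e^{q_n}-1-q_n)\big].\]
\item If $\bar\Phi(E)<\infty$, then~\eqref{eq:cell} has a unique minimizer $g^E$. Almost surely, for all $R$, there exist correctors $\psi^{E,\e}:\Lb\cap B_{R/\e}\to\R^3$ such that
\[s_e+[E]_n+\D_e\psi^{E,\e}=g_e^E\quad\text{on all edges in $B_{R/\e}$},\qquad\lim_{\e\downarrow0}\e\max|\psi^{E,\e}|=0.\]
\end{enumerate}
\end{theor1}

For a perfect crystal, $s\equiv1$ and $\xi\equiv0$, we find $\bar\Phi(E)=c_0\sum_n\Phi(2+[E]_n|2)$. Its Hessian $c_0\sum_n(2+[E]_n)^{-1}n^{\otimes4}$ has the form of the lubrication viscosity of~\cite{FA,NK}, evaluated at the current gaps.

\subsection{Homogenization result}
Let $w_\e(t)$ be the function equal to $\e w_x(t)$ on the Voronoi cell of $\e x$ in $\e\Lb$. The displacement in macroscopic units is thus $\delta w_\e$. We set
\begin{gather*}
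\Wc:=\big\{v\in\Ld^\infty(\R^3)^3:v=0\text{ outside }U,\ \D(v)\in\Ld^1(\R^3)^{3\times3}\big\},\\
\bar J_t(v):=\int_U\bar\Phi(\D(v))-\int_UF(t)\cdot v.
\end{gather*}
The Euler--Lagrange equation of $\bar J_t$ is formally the time integral of~\eqref{eq:formal}.

\begin{theor1}[Homogenization result]\label{th:main}
Let Assumption~{\rm(H)} hold and let $\delta=\delta(\e)>0$ satisfy $\delta/\e^2\to0$ as $\e\downarrow0$. Then the following hold almost surely, for all $f$ and all $T<\infty$.
\begin{enumerate}[\rm(i)]
\item \emph{Propagation of a logarithmic moment:} For small $\e$, the solution of~\eqref{eq:stokes} and~\eqref{eq:init} exists on $[0,T]$ without contact, and
\[\limsup_{\e\downarrow0}\sup_{t\le T}\Big(\|w_\e(t)\|_{\Ld^\infty}+\e^3\sum_e(1+g_e(t))|\!\log g_e(t)|\Big)<\infty.\]
\item \emph{Macroscopic motion:} The functional $\bar J_t$ has a unique minimizer $\bar w(t)$ in $\Wc$, and $w_\e\to\bar w$ in $C([0,T];\Ld^p(\R^3)^3)$ for all $1\le p<\infty$.
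\item \emph{Microstructure:} Set $\bar g(t,x):=g^{\D(\bar w)(t,x)}$. For all $t\le T$, $n\in\Nc$, and $\varphi\in C_b(\R^3\times\R)$,
\[\frac{\e^3}{\sqrt2}\sum_x\varphi\big(\e x,g_{(x,n)}(t)\big)\to\int_U\E\big[\varphi(x,\bar g_n(t,x))\big]\,dx.\]
\item \emph{Force balance:} For all $t\le T$ we have $\log\bar g_n(t)\in\Ld^1(U\times\Omega)$. Consider the six measures on $U$ that give mass $\frac{\e^3}{\sqrt2}\log(g_{(x,n)}(t)/g_{(x,n)}(0))$ to each point $\e x$. Their joint weak limit points have the form $\E[\log(\bar g_n(t)/\gamma_n)]-\mu_n$ with measures $\mu_n\ge0$, and
\begin{equation}\label{eq:balance}
-\Div\Big(c_0\sum_n\Big(\E\Big[\log\frac{\bar g_n(t)}{\gamma_n}\Big]-\mu_n\Big)n\otimes n\Big)=F(t)\qquad\text{in $U$}.
\end{equation}
\end{enumerate}
\end{theor1}

In particular, the limiting state depends on the loading history only through the total impulse $F(t)$. The measures $\mu_n$ describe force chains, that is, compression carried by a vanishing fraction of the contacts. The next result shows that they do occur, and that inverse moments are not propagated.

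\begin{prop1}[Loss of inverse moments]\label{prop:loss}
There exist an ensemble satisfying Assumption~{\rm(H)}, with $2\le g_e(0)\le4$ for all $e$, and a time-independent continuous force $f$, such that in the setting of Theorem~\ref{th:main} we have almost surely
\[\e^3\sum_eg_e(1)^{-1}\to\infty,\]
and the measures $\mu_n$ do not all vanish at $t=1$.
\end{prop1}

\begin{prop1}[Sharpness of the scaling]\label{prop:sharp}
Let $s\equiv1$, $\xi\equiv0$, and $f=\nabla\varphi$ with $0\ne\varphi\in C^\infty_c(U)$. If $\delta/\e^2\to\infty$ and $\delta/\e\to0$, then conclusions~{\rm(i)} and~{\rm(ii)} of Theorem~\ref{th:main} cannot both hold for any $T>0$.
\end{prop1}

\subsection{Main technical tool}
Theorem~\ref{th:main} rests on the following deterministic estimate. Set
\[\kappa:=\frac\delta{\e^2},\qquad\kappa_*:=(\kappa|\!\log\kappa|)^\frac12,\qquad J_t^\e(g,w):=c_0\e^3\sum_e\Phi(g_e|g_e(0))-\e^4\sum_xF(t,\e x)\cdot w_x.\]

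\begin{theor1}[Entropy identity]\label{th:ent}
Let $\e\le1$, $1\le s_x\le K$, and $|f|\le K$ on $[0,T]\times\overline U$. Let $w(0)$ be supported in $\Lambda_\e$, with $|w_x(0)|\le K$, $g_e(0)>0$, and $\e^3\sum_e|\!\log g_e(0)|^2\le K$. If $\kappa$ is small enough, depending only on $U,K,T$, then the solution of~\eqref{eq:stokes} exists on $[0,T]$ and satisfies, for all $t\le T$,
\begin{equation}\label{eq:apriori}
\|w(t)\|_\e+\e^3\sum_e(1+g_e(t))|\!\log g_e(t)|\lesssim1,\qquad0\le g_e(t)-\ell_e(w(t))\lesssim\kappa.
\end{equation}
For all $v$ supported in $\Lambda_\e$,
\begin{equation}\label{eq:impulse}
\Big|c_0\e^3\sum_e\log\frac{g_e(t)}{g_e(0)}\,\D_ev-\e^4\sum_xF(t,\e x)\cdot v_x\Big|\lesssim\kappa_*\|v\|_\e.
\end{equation}
For all $\tilde w$ supported in $\Lambda_\e$ with $\ell(\tilde w)\ge0$,
\begin{equation}\label{eq:pyth}
J_t^\e(g(t),w(t))+c_0\e^3\sum_e\Phi\big(\ell_e(\tilde w)|g_e(t)\big)=J_t^\e(\ell(\tilde w),\tilde w)+O(\kappa_*).
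\end{equation}
\end{theor1}

Relation~\eqref{eq:pyth} is an approximate form of the Pythagorean identity for entropic projections~\cite{Cs}.

\section{Entropy identity}
In this section we prove Theorem~\ref{th:ent}, after two preliminary lemmas.

\subsection{Lattice inequalities}
The edges of $\Lb$ are those of a tiling of $\R^3$ by regular tetrahedra and octahedra. Cut each octahedron into four tetrahedra along its diagonal parallel to $e_1$, and let $\hat v$ be the resulting piecewise affine interpolation of $v:\Lb\to\R^3$. Both polyhedra are infinitesimally rigid: if $\D_ev=0$ on all edges of a tile, then $v$ is a rigid motion on its vertices. By linearity, we deduce on each tile
\begin{equation}\label{eq:interp}
|\!\D(\hat v)|\lesssim\max\{|\!\D_ev|:e\text{ edge of the tile}\}.
\end{equation}

\begin{lem}\label{lem:lat}$ $
\begin{enumerate}[\rm(i)]
\item If $v$ is supported in $\Lambda_\e$, then
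\[\sum_x|v_x|\lesssim\e^{-1}\sum_e|\!\D_ev|,\qquad\e^3\sum_e|\nabla_ev|^2\lesssim\e^{-1}\|v\|_\e^2.\]
If in addition $\D_ev\ge-A$ for all $e$, with $A\ge0$, then $\|v\|_\e\lesssim A$.
\item Let $R\ge1$ be an integer. If $\D_ev\ge-A$ on all edges in $B_{4R}(x)$, with $A\ge0$, then
\[|v_x|\lesssim AR+R^{-3}\sum_{y\in\Lb\cap B_{4R}(x)}|v_y|.\]
\end{enumerate}
\end{lem}

Item~(ii) is a lattice version of the local boundedness of monotone maps, cf.~\cite{AA}, with monotonicity in six directions only.

\begin{proof}
Along a lattice row in direction $n$, the function $n\cdot v$ has increments $\D_ev$ and vanishes outside a segment of length $O(\e^{-1})$. As $\Nc$ spans $\R^3$, this gives the first inequality in~(i). It also gives the last one, since the increments along the row sum to zero. Korn's inequality for $\hat v$ and~\eqref{eq:interp} yield $\sum|\nabla_ev|^2\lesssim\sum|\!\D_ev|^2\lesssim\max|v|\sum|\!\D_ev|$, which is the second one.

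We turn to~(ii). For $n\in\pm\Nc$, and as long as the points involved lie in $B_{4R}(x)$,
\begin{equation}\label{eq:ray}
n\cdot v_y\le AR+\frac1R\sum_{j=1}^Rn\cdot v_{y+jn}.
\end{equation}
Each $n\in\pm\Nc$ lies in two close-packed planes, and in each of them it is the sum of two elements of $\pm\Nc$ that are not parallel to it. Apply~\eqref{eq:ray} at $y=x$, split $n$ in this way, and apply~\eqref{eq:ray} to each summand $n'$. Then split $n'$ in the plane that does not contain $n$, and apply~\eqref{eq:ray} to each new summand $n''$. This bounds $n\cdot v_x$ by $7AR$ plus four averages of $|v|$ over the points $x+jn+j'n'+j''n''$ with $1\le j,j',j''\le R$. In each average the $R^3$ points are distinct, since $n,n',n''$ are linearly independent. The claim follows.
\end{proof}

\subsection{Lubrication estimates}
For an admissible field $u$ equal to $V_x+\omega_x\times(\cdot-X_x)$ on $I_x$, we write
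\[\dot\rho_e:=\nu_e\cdot\nabla_eV,\qquad\dot\nu_e:=\frac{\nabla_eV-\dot\rho_e\nu_e}{|X_y-X_x|}\]
for the induced rates of change of $\rho_e$ and $\nu_e$. We also set $a_e:=\frac{a_xa_y}{a_x+a_y}$ and $c_e:=6\pi a_e^2$. Note that $c_e=c_0+O(\delta)$ for radii of the form~\eqref{eq:balls}.

\begin{lem}\label{lem:lub}
There is a universal $\eta_0>0$ such that the following hold, with universal constants, whenever all gaps are positive and $|X_x-x|+|a_x-\frac12|\le\eta_0$ for all $x\in\Lb$.
\begin{enumerate}[\rm(i)]
\item For all admissible $u$,
\[\sum_x|\omega_x|^2+\sum_e\frac{\dot\rho_e^2}{\rho_e}+\sum_e|\!\log\rho_e|\big(|\dot\nu_e-\omega_x\times\nu_e|^2+|\dot\nu_e-\omega_y\times\nu_e|^2\big)\lesssim\|\nabla u\|_{\Ld^2}^2.\]
\item For all $v$ supported in $\Lambda_\e$ there is an admissible field $Pv$, equal to $v_x$ on each $I_x$, such that for all admissible $u$,
\[\Big|\int_{\R^3}\nabla u:\nabla Pv-\sum_ec_e\frac{\dot\rho_e}{\rho_e}\,\nu_e\cdot\nabla_ev\Big|\lesssim\|\nabla u\|_{\Ld^2}\Big(\sum_x|v_x|^2+\sum_e|\!\log\rho_e||\nabla_ev|^2\Big)^\frac12.\]
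\end{enumerate}
\end{lem}

\begin{proof}
Fix a small universal $r_0>0$, and then $\eta_0\ll r_0^2$. The proof has three steps.

\step1 An exact identity in the necks.\\
For an edge $e$ with endpoints $x,y$, we use coordinates $Z=(Z',z)$ with origin $p_e:=X_x+a_x\nu_e$ and with $z$-axis along $\nu_e$. We write $r=|Z'|$ and $e_r=Z'/r$. The two facing surfaces are $z=-b_x(r)$ and $z=\rho_e+b_y(r)$, where $b_x(r):=a_x-(a_x^2-r^2)^{1/2}$. The neck $N_e$ is the region between them with $r<r_0$. Distinct necks are at distance $\gtrsim1$ from each other. Set
\[H:=\rho_e+b_x+b_y=\rho_e+\frac{r^2}{2a_e}+O(r^4),\qquad\zeta:=\frac{z+b_x}H,\qquad G_e:=\frac{3r(2\zeta-1)}{H^2}.\]
In $N_e$ we have $r^2+|z|\lesssim H$, and direct integration gives
\begin{equation}\label{eq:me}
\int_{N_e}H^{-2}\lesssim|\!\log\rho_e|,\qquad m_e:=\int_{N_e}G_e^2=6\pi\int_0^{r_0}\frac{r^3}{H^3}\,dr=\frac{c_e}{\rho_e}+O(|\!\log\rho_e|).
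\end{equation}
We claim that every admissible $u$ satisfies
\begin{equation}\label{eq:flux}
\int_{N_e}G_e\,\partial_z(u\cdot e_r)=m_e\dot\rho_e.
\end{equation}
Let $\bar u(r,z)$ be the angular average of $u\cdot e_r$. It vanishes on both surfaces, because $u$ is a rigid motion there. The flux of $u$ out of $N_e\cap\{|Z'|<r\}$ through the two spherical caps is $\pi r^2\dot\rho_e$, so incompressibility gives $\int\bar u\,dz=-\frac r2\dot\rho_e$. As $\partial_zG_e=6rH^{-3}$ does not depend on $z$, an integration by parts yields $\int G_e\partial_z\bar u\,dz=3r^2H^{-3}\dot\rho_e$, and~\eqref{eq:flux} follows.

\step2 Proof of~(i).\\
We have $|\omega_x|^2\lesssim\int_{I_x}|\nabla u|^2$, and~\eqref{eq:me}--\eqref{eq:flux} give $\dot\rho_e^2/\rho_e\lesssim m_e\dot\rho_e^2\le\int_{N_e}|\nabla u|^2$. For the last sum, let $\tilde u$ be the difference between $u$ and the rigid motion of $I_x$. It vanishes on $I_x$, hence
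\[\int_{N_e}H^{-2}|\tilde u|^2\lesssim\int_{N_e}|\partial_z\tilde u|^2\lesssim\int_{N_e\cup I_x}|\nabla u|^2.\]
On $I_y$, it is the sum of a rotation about $X_y$, which is tangent to $\partial I_y$, and of the constant $\dot\rho_e\nu_e+Y$, where
\[Y:=|X_y-X_x|\,(\dot\nu_e-\omega_x\times\nu_e)\perp\nu_e.\]
Let $\phi(Z'):=(Y\cdot Z')(1-r/r_0)H^{-2}$, which is odd and satisfies $|\nabla\phi|\lesssim|Y|H^{-2}$. The divergence theorem gives
\[-\int_{N_e}\tilde u\cdot\nabla\phi=\int_{|Z'|<r_0}\phi\,Y\cdot\nabla b_y\gtrsim|Y|^2\int_0^{r_0/2}\frac{r^3}{H^2}\,dr\gtrsim|Y|^2|\!\log\rho_e|.\]
By~\eqref{eq:me}, the left-hand side is $\lesssim|Y||\!\log\rho_e|^{1/2}\|\nabla u\|_{\Ld^2(N_e\cup I_x)}$. This bounds the term with $\omega_x$, and the term with $\omega_y$ is symmetric.

\step3 Proof of~(ii).\\
As in~\cite{GVH,D}, we cut off a vector potential with the cubic $h(\zeta):=\zeta^2(3-2\zeta)$. For $r\ge r_0/2$ the two surfaces are at distance $\gtrsim1$. We can thus choose functions $\chi_x\in W^{2,\infty}(\R^3)$, supported in $B_1(x)$, with the following properties: $\chi_x=1$ on $I_x$; $\chi_x=0$ on the other balls and on the necks not adjacent to $I_x$; $\chi_y=1-\chi_x=h(\zeta)$ on $N_e$; and derivatives up to order two are $O(1)$ outside the necks. Given smooth cut-offs $\vartheta_e$ with disjoint supports, with bounded derivatives, and equal to $1$ on $N_e$, set
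\[\Theta_x:=\tfrac12v_x\times(\cdot-X_x)+\tfrac12\sum_{e\ni x}\nabla\Big(\vartheta_e\,\big(v_x\times(X_x-p_e)\big)\cdot(\cdot-p_e)\Big),\qquad Pv:=\sum_x\curl(\chi_x\Theta_x).\]
Since $\curl\Theta_x=v_x$, the field $Pv$ is admissible and equals $v_x$ on $I_x$. The integral of $|\nabla Pv|^2$ outside the necks is $\lesssim\sum|v_x|^2$. In $N_e$ we have $\Theta_x=\frac12v_x\times Z$ and $\Theta_y=\frac12v_y\times Z$, so that, with $b:=\nabla_ev$ and $h=h(\zeta)$,
\[Pv=v_x+hb+\tfrac12(Z\cdot\nabla h)\,b-\tfrac12(b\cdot\nabla h)\,Z.\]
We have $|\nabla_{Z'}^j\partial_z^kh|\lesssim H^{-j/2-k}$ for $j+k\le2$, together with $|Z'|\lesssim H^{1/2}$ and $|z|\le H$. Hence all terms in $\nabla Pv$ are $O(|b|/H)$, except for the $z$-derivative of $-\frac12(b\cdot\nu_e)(\partial_zh)Z'$, which equals $(b\cdot\nu_e)G_ee_r$. In other words,
\[\nabla Pv=(\nu_e\cdot\nabla_ev)\,G_e\,e_r\otimes\nu_e+O(|\nabla_ev|/H)\qquad\text{in $N_e$}.\]
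By~\eqref{eq:flux} and~\eqref{eq:me}, this proves~(ii) with $m_e$ in place of $c_e/\rho_e$. The difference is $\lesssim\sum|\!\log\rho_e||\dot\rho_e||\nabla_ev|$, and it is estimated by the Cauchy--Schwarz inequality and~(i).
\end{proof}

\subsection{Proof of Theorem~\ref{th:ent}}
Let $T_*$ be the supremum of the times $t\le T$ up to which the solution exists without contact and $\max|w_x|<\delta^{-1/2}$. As $\delta\le\kappa$ is small, we have $T_*>0$, and Lemma~\ref{lem:lub} applies on $[0,T_*)$. We work on this interval and proceed in four steps.

\step1 Control of the geometry.\\
Expanding $|n+\delta\nabla_ew|$, we find
\begin{equation}\label{eq:lin}
0\le g_e-\ell_e(w)\le\tfrac\delta2|\nabla_ew|^2.
\end{equation}
Since $g_e>0$, this gives $\D_ew\ge-2K-2$. Lemma~\ref{lem:lat}(i) and~\eqref{eq:lin} then yield
\begin{equation}\label{eq:geom}
\|w\|_\e\lesssim1,\qquad|g_e-\ell_e(w)|\lesssim\kappa,\qquad|\nu_e-n|\lesssim\e\kappa,\qquad\e g_e+\e^3\sum_{e'}g_{e'}\lesssim1.
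\end{equation}
For small $\kappa$ we deduce $\max|w_x|\le\frac12\delta^{-1/2}$ and $\delta g_e^2\le1$. The latter implies $\rho_e\le g_e\le\rho_e^{-1}$, so that $\lambda_e:=\log g_e$ satisfies
\begin{equation}\label{eq:logs}
|\lambda_e|\le|\!\log\rho_e|\le|\!\log\delta|+|\lambda_e|.
\end{equation}

\step2 Bound on the dissipation: we show that
\begin{equation}\label{eq:diss}
\e^3\|\nabla u\|_{\Ld^2}^2\lesssim\delta.
\end{equation}
Since $\dot g_e=\nu_e\cdot\nabla_e\dot w$, Lemma~\ref{lem:lat}(i) and~\eqref{eq:geom} give
\[\e\sum_x|\dot w_x|\lesssim\sum_e|\!\D_e\dot w|\lesssim\sum_e|\dot g_e|+\kappa\,\e\sum_x|\dot w_x|,\]
and the last term can be absorbed. Testing~\eqref{eq:weak} with $u$ and using Lemma~\ref{lem:lub}(i), we get
\[\|\nabla u\|_{\Ld^2}^2\lesssim\delta\e\sum_x|\dot w_x|\lesssim\sum_e|\dot\rho_e|\le\Big(\sum_e\rho_e\Big)^\frac12\Big(\sum_e\frac{\dot\rho_e^2}{\rho_e}\Big)^\frac12\lesssim(\delta\e^{-3})^\frac12\|\nabla u\|_{\Ld^2},\]
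which is~\eqref{eq:diss}.

\step3 Integration in time: we show that~\eqref{eq:impulse} holds with right-hand side $\kappa_*M(t)\|v\|_\e$, where
\[M(t):=1+\sup_{t'\le t}\e^3\sum_e|\lambda_e(t')|.\]
Fix $t<T_*$ and assume $\|v\|_\e\le1$. We let the test velocities rotate with the particles: define $\tilde v_x$ on $[0,t]$ by
\[\tfrac d{dt'}\tilde v_x=\omega_x\times\tilde v_x,\qquad\tilde v_x(t)=v_x.\]
Then $|\tilde v_x|\le\e^{-1}$ and $|\tilde v_x-v_x|\le\e^{-1}\int_0^t|\omega_x|$. By Lemma~\ref{lem:lub}(i), \eqref{eq:diss}, and Lemma~\ref{lem:lat}(i), we deduce on $[0,t]$
\begin{equation}\label{eq:rot}
\e^3\sum_x|\tilde v_x-v_x|^2\lesssim\kappa,\qquad\e^3\sum_e|\nabla_e\tilde v|^2\lesssim\e^{-1}.
\end{equation}
We test~\eqref{eq:weak} with $P\tilde v$ at each time in $[0,t]$. As $\dot\rho_e/\rho_e=\dot\lambda_e$, Lemma~\ref{lem:lub}(ii) together with~\eqref{eq:logs}--\eqref{eq:rot} gives
\begin{equation}\label{eq:inst}
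\Big|\e^3\sum_ec_e\dot\lambda_e\,\nu_e\cdot\nabla_e\tilde v-\e^4\sum_xf\cdot\tilde v_x\Big|\lesssim\delta^\frac12\big(\e^{-2}M(t)+\e^{-1}|\!\log\delta|\big)^\frac12\lesssim\kappa_*M(t),
\end{equation}
where we used $\e|\!\log\delta|\lesssim|\!\log\kappa|$. We integrate this over $[0,t]$ and integrate by parts in the first sum. The choice of $\tilde v$ ensures that
\[\tfrac d{dt'}(\nu_e\cdot\nabla_e\tilde v)=(\dot\nu_e-\omega_y\times\nu_e)\cdot\tilde v_y-(\dot\nu_e-\omega_x\times\nu_e)\cdot\tilde v_x.\]
These are precisely the quantities that Lemma~\ref{lem:lub}(i) controls with a logarithmic weight. The Cauchy--Schwarz inequality, \eqref{eq:logs}, and~\eqref{eq:diss} therefore give
\[\e^3\sum_e|\lambda_e|\big|\tfrac d{dt'}(\nu_e\cdot\nabla_e\tilde v)\big|\lesssim\e^{-1}M(t)^\frac12\delta^\frac12\le\kappa^\frac12M(t).\]
We are left with
\[\e^3\sum_ec_e\big[\lambda_e\,\nu_e\cdot\nabla_e\tilde v\big]_0^t=\e^4\sum_x\int_0^tf\cdot\tilde v_x+O(\kappa_*M(t)).\]
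By~\eqref{eq:geom}, replacing $c_e\nu_e$ by $c_0n$ produces an error $O(\kappa M(t))$. By~\eqref{eq:rot} and the assumption $\e^3\sum|\lambda_e(0)|^2\le K$, replacing $\tilde v$ by $v$ in the initial term and in the force term produces an error $O(\kappa^{1/2})$. This proves the claim.

\step4 Conclusion.\\
Let $\tilde w$ be supported in $\Lambda_\e$ with $\ell(\tilde w)\ge0$. By Lemma~\ref{lem:lat}(i), the field $v=\tilde w-w(t)$ satisfies $\|v\|_\e\lesssim1$, and $\D_ev=\ell_e(\tilde w)-g_e(t)+O(\kappa)$. Step~3 gives
\begin{equation}\label{eq:var}
c_0\e^3\sum_e\log\frac{g_e(t)}{g_e(0)}\,\big(\ell_e(\tilde w)-g_e(t)\big)=\e^4\sum_xF(t,\e x)\cdot(\tilde w_x-w_x(t))+O(\kappa_*M(t)).
\end{equation}
First take $\tilde w=0$, so that $\ell_e(\tilde w)=s_e\in[2,2K]$. For all $g>0$, since $\lambda_e(0)\le C$,
\[(g-s_e)\log g\ge\tfrac12(1+g)|\!\log g|-C,\qquad(g-s_e)\lambda_e(0)\le Cg+2K|\lambda_e(0)|.\]
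Inserting this into~\eqref{eq:var} and using~\eqref{eq:geom}, we obtain
\[\e^3\sum_e(1+g_e(t))|\lambda_e(t)|\lesssim1+\kappa_*M(t).\]
Taking the supremum in time, we get $M(t)\lesssim1$ for small $\kappa$. In particular, the finitely many moving gaps stay bounded away from zero on $[0,T_*)$. In view of Step~1, we conclude that $T_*=T$ and that the solution exists on $[0,T]$. This proves~\eqref{eq:apriori} and~\eqref{eq:impulse}. Finally, \eqref{eq:pyth} follows from~\eqref{eq:var} and the identity $\Phi(a|c)=\Phi(b|c)+(a-b)\log\frac bc+\Phi(a|b)$.\qed

\section{Homogenization}
This section contains the proofs of Theorems~\ref{th:cor} and~\ref{th:main}. We use two standard facts about integrable fields on a ball $B_R$ with integrable symmetric gradient~\cite[Chapter~II]{Temam}. First, this space embeds compactly in $\Ld^1(B_R)^3$. Second, the $\Ld^1(B_R)$ distance from such a field $v$ to the rigid motions is $\lesssim R\|\!\D(v)\|_{\Ld^1(B_R)}$.

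\subsection{Proof of Theorem~\ref{th:cor}}
We argue in two steps.

\step1 The cell problem.\\
As $\gamma\le4K$, the sublevel sets of $\Hc$ are uniformly integrable. They are convex and closed, hence weakly compact in $\Ld^1(\Omega)^\Nc$. The function
\[\Psi(p):=\inf_{p'\in\Pc}\Hc(\gamma+p+p'),\qquad p\in\Ld^1(\Omega)^\Nc,\]
is therefore convex and lower semicontinuous, and the infimum is attained when it is finite. By definition, $\bar\Phi(E)=\Psi([E])$. Strict convexity of $\Hc$ gives the uniqueness of $g^E$.

Every $g\in\Gc(E)$ satisfies $\E[g_n]=2\E[s]+[E]_n$. This shows that $\bar\Phi$ has bounded sublevel sets and is infinite if $[E]_n<-2\E[s]$ for some $n$. It also shows that $g^E$ determines $E$, so that $\bar\Phi$ is strictly convex on its domain. If $[E]_n\ge-2$ for all $n$, the bounded field $s_e+[E]_n$ belongs to $\Gc(E)$, and it has finite entropy by~(H). Since $\Hc(\gamma)=0$, this proves~(i).

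Next, for $b>0$ and $q\in\R$,
\begin{equation}\label{eq:young}
\sup_{a\ge0}\big(q(a-b)-\Phi(a|b)\big)=b(e^q-1-q),
\end{equation}
with equality at $a=be^q$. The Legendre transform of $\Psi$ at $c_0q$ thus equals $c_0\sum_n\E[\gamma_n(e^{q_n}-1-q_n)]$ if $q\in\Sc$, and it is infinite otherwise. Item~(ii) follows from the Fenchel--Moreau theorem.

\step2 Uniform sublinearity.\\
The field $p_e:=g_e^E-s_e-[E]_n$ belongs to $\Pc$ and is bounded below. Choose $\phi^j\in\Ld^\infty(\Omega)^3$ with $\D\phi^j\to p$ in $\Ld^1$ and almost surely. On a finite set of edges, strains form a closed subspace. Hence, almost surely, there exists $\psi^\e$ on $\Lb\cap B_{4R/\e}$ with $\D_e\psi^\e=p_e$. We subtract from it the rigid motion that minimizes its $\ell^1$ norm on $\Lb\cap B_{2R/\e}$. Apply the second fact above to the interpolation of $\psi^\e-\phi^j$ on $B_{3R/\e}$. By~\eqref{eq:interp}, the boundedness of $\phi^j$, and the ergodic theorem, we find
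\[\limsup_{\e\downarrow0}\e^4\sum_{x\in\Lb\cap B_{2R/\e}}|\psi_x^\e|\lesssim R^4\,\E\big[|p-\D\phi^j|\big].\]
Letting $j\uparrow\infty$, the left-hand side vanishes. Since $\D_e\psi^\e$ is bounded below, Lemma~\ref{lem:lat}(ii) at scale $\lfloor\eta/\e\rfloor$ gives $\limsup_\e\e\max_{B_{R/\e}}|\psi^\e|\lesssim(1+|E|)\eta$ for all small $\eta>0$. This proves~(iii).\qed

\subsection{Proof of Theorem~\ref{th:main}}
By the Lindel\"of property, the supremum in Theorem~\ref{th:cor}(ii) can be restricted to a countable set $\Sc_0\ni0$ that does not depend on $E$. We only use these self-stresses, the fields $s,\gamma$, and the fields $g^E$ for rational $E$. We fix a realization for which Theorem~\ref{th:cor}(iii) holds for all rational $E$ in the domain of $\bar\Phi$, and for which the ergodic theorem holds, with continuous macroscopic weights, for the joint laws of these fields and for the countably many integrable functions of them that appear below. The proof has six steps.

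\step1 Initial data and compactness.\\
By~\eqref{eq:init} we have $|\beta_y-\beta_x|\le\frac1K(1-\beta_x)$ for neighbors $x,y$. Together with~\eqref{eq:lin} and $s_e\ge2$, this gives
\begin{equation}\label{eq:g0}
g_e(0)\ge\beta_x\gamma_e+(1-\beta_x)\ge\gamma_e^{\beta_x},\qquad|g_e(0)-\gamma_e|\lesssim1-\beta_x+\delta.
\end{equation}
In particular $|\!\log g_e(0)|\le|\!\log\gamma_e|+C$. By~(H), Theorem~\ref{th:ent} thus applies for small $\e$, with a larger $K$, and~(i) follows. Note that $\beta_x\to1$ uniformly for $\e x$ in compact subsets of $U$.

Let $t_\e\to t$ in $[0,T]$, and write $w=w(t_\e)$ and $g=g(t_\e)$. By~\eqref{eq:apriori} and~\eqref{eq:interp}, the fields $\e\hat w(\cdot/\e)$ are bounded in $\Ld^\infty$ and their symmetric gradients are uniformly integrable. By Lemma~\ref{lem:lat}(i), they differ from $w_\e(t_\e)$ by $O(\e^{1/2})$ in $\Ld^2$. Along a subsequence, $w_\e(t_\e)$ therefore converges to some $w_*\in\Wc$ in $\Ld^p$ for all $p<\infty$.

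\step2 Lower bound: along this subsequence,
\begin{equation}\label{eq:liminf}
\liminf_{\e\downarrow0}J^\e_{t_\e}(g,w)\ge\sqrt2\,\bar J_t(w_*).
\end{equation}
The force term converges, so we only consider the entropy. Take finitely many $q^k\in\Sc_0$ and $\chi_k\in C_c^\infty(U)$ with $\chi_k\ge0$ and $\sum_k\chi_k\le1$. By~\eqref{eq:young},
\[\Phi(g_e|g_e(0))\ge\sum_k\chi_k(\e x)\Big(q_e^k(g_e-g_e(0))-g_e(0)\big(\exp(q_e^k)-1-q^k_e\big)\Big).\]
Here $g_e-g_e(0)=\D_e(w-w(0))+O(\kappa)$, and $g_e(0)-\gamma_e\to0$ uniformly on the support of $\chi_k$. As $q^k$ is a self-stress, a summation by parts gives, for any $v$,
\[\sum_{x,n}\chi_k(\e x)\,q^k_{(x,n)}\D_{(x,n)}v=\sum_{x,n}\big(\chi_k(\e x-\e n)-\chi_k(\e x)\big)\,q^k_{(x-n,n)}\,n\cdot v_x.\]
We take $v=w-w(0)$ and use the strong convergence of $w_\e(t_\e)$ and the ergodic theorem. This leads to
\[\liminf_{\e\downarrow0}c_0\e^3\sum_e\Phi(g_e|g_e(0))\ge\sqrt2\sum_k\int_U\chi_k\,A_{q^k}(\D(w_*)).\]
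Optimizing over the $\chi_k$, exhausting $\Sc_0$, and using monotone convergence, we get~\eqref{eq:liminf}.

\step3 Approximation of competitors.\\
Let $v\in\Wc$ with $\bar J_t(v)<\infty$ and let $\eta>0$. Set $E_0:=0$ and $g^0_e:=s_e$, so that $g^0\in\Gc(0)$ and $\Hc(g^0)<\infty$. We claim that there exist $v^\eta\in C^\infty_c(U)^3$, rational matrices $E_1,\ldots,E_m$ in the domain of $\bar\Phi$, and a Lipschitz partition of unity $\theta_0,\ldots,\theta_m$, with $\inf\theta_0>0$ and with $\theta_1,\ldots,\theta_m$ compactly supported in $U$, such that, setting $g^k:=g^{E_k}$ for $k\ge1$,
\begin{equation}\label{eq:approx}
\|v^\eta-v\|_{\Ld^1}\le\eta,\qquad\D(v^\eta)=\sum_{k}\theta_kE_k,\qquad\sum_{k=0}^m\int_U\theta_k\Hc(g^k)\le\int_U\bar\Phi(\D(v))+\eta.
\end{equation}
Take $\alpha<1$ close to $1$. As $U$ is convex, $\alpha v(\cdot/\alpha)$ has compact support in $U$. Let $v'\in C^\infty_c(U)^3$ be a mollification of it. By Jensen's inequality, $\int\bar\Phi(\D(v'))\le\int\bar\Phi(\D(v))$, and $\D(v')$ takes its values in a sublevel set of $\bar\Phi$. Since $0$ is interior to the domain of $\bar\Phi$, the field $\alpha\D(v')$ takes its values in a compact subset of the interior, where $\bar\Phi$ is continuous. Moreover, $\bar\Phi(\alpha\D(v'))\le\bar\Phi(\D(v'))$. Choose a fine triangulation of $\Ms$ with rational vertices $E_k$, $k\ge1$, and let $\theta_k'$ be the barycentric coordinates of $\alpha\D(v')$. Then $\sum_k\theta'_k\bar\Phi(E_k)$ is uniformly close to $\bar\Phi(\alpha\D(v'))$. Finally, let $\chi\in C^\infty_c(U;[0,1])$ be equal to $1$ on the support of $v'$ and outside a subset of $U$ of small measure. The claim holds with $v^\eta:=\alpha^2v'$, $\theta_k:=\alpha\chi\theta_k'$, and $\theta_0:=1-\alpha\chi$.

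\step4 Upper bound and proof of~(ii).\\
We glue the correctors with this partition of unity, in the spirit of~\cite{DG-unb}:
\[\tilde w_x:=\tfrac1\e v^\eta(\e x)+\sum_{k\ge1}\theta_k(\e x)\psi_x^{E_k,\e}.\]
This field is supported in $\Lambda_\e$. By Theorem~\ref{th:cor}(iii) and since $\inf\theta_0>0$, we have, uniformly in $e$ as $\e\downarrow0$,
\begin{equation}\label{eq:ltilde}
\ell_e(\tilde w)=\theta_0(\e x)\,(s_e+o(1))+\sum_{k\ge1}\theta_k(\e x)\,g_e^k.
\end{equation}
In particular $\ell(\tilde w)\ge0$ for small $\e$; this is where sublinearity in $\Ld^\infty$ is needed. By~\eqref{eq:g0}, we have for all $a\ge0$
\[\Phi(a|g_e(0))\le\Phi(a|\gamma_e)+C(1+a)(1-\beta_x)+C\delta,\]
and also $\Phi(s_e+o(1)|\gamma_e)\le\Phi(s_e|\gamma_e)+o(1)(1+|\!\log\gamma_e|)$. Using convexity in~\eqref{eq:ltilde}, the ergodic theorem, and~\eqref{eq:approx}, we deduce
\[\limsup_{\e\downarrow0}J^\e_{t_\e}(\ell(\tilde w),\tilde w)\le\sqrt2\,\bar J_t(v)+C\eta.\]
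Inserting this and~\eqref{eq:liminf} into~\eqref{eq:pyth}, we arrive at
\begin{equation}\label{eq:final}
\sqrt2\,\bar J_t(w_*)+\limsup_{\e\downarrow0}c_0\e^3\sum_e\Phi(\ell_e(\tilde w)|g_e)\le\sqrt2\,\bar J_t(v)+C\eta.
\end{equation}
As $v$ and $\eta$ are arbitrary, $w_*$ minimizes $\bar J_t$. The minimizer $\bar w(t)$ is unique by strict convexity. Hence $w_\e(t_\e)\to\bar w(t)$ whenever $\e\downarrow0$ and $t_\e\to t$. This implies that $\bar w$ is continuous in time and that the convergence is uniform on $[0,T]$.

\step5 Proof of~(iii).\\
We take $t_\e=t$ and $v=\bar w(t)$. Since $(\sqrt a-\sqrt b)^2\le\Phi(a|b)$ and $\e^3\sum(\ell_e(\tilde w)+g_e)\lesssim1$, relations~\eqref{eq:final} and~\eqref{eq:ltilde} give
\begin{equation}\label{eq:close}
\limsup_{\e\downarrow0}\e^3\sum_e|g_e(t)-\tilde g^\eta_e(\e x)|\lesssim\eta^\frac12,\qquad\tilde g^\eta(x):=\sum_{k=0}^m\theta_k(x)g^k\in\Gc(\D(v^\eta)(x)).
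\end{equation}
We show that $\tilde g^\eta\to\bar g(t)$ in $\Ld^1(U\times\Omega)$ as $\eta\downarrow0$. Set $L:=\int_U\bar\Phi(\D(\bar w(t)))$, so that $\int_U\Hc(\tilde g^\eta)\le L+\eta$ by~\eqref{eq:approx}. The midpoint $g'$ of $\tilde g^\eta$ and $\tilde g^{\eta'}$ has mean strain $\frac12\D(v^\eta+v^{\eta'})$, so the minimality of $\bar w(t)$ gives $\int_U\Hc(g')\ge L-C(\eta+\eta')$. Hence
\[c_0\sum_n\int_U\E\big[\Phi(\tilde g_n^\eta|g_n')+\Phi(\tilde g_n^{\eta'}|g_n')\big]=\int_U\big(\Hc(\tilde g^\eta)+\Hc(\tilde g^{\eta'})-2\Hc(g')\big)\lesssim\eta+\eta'.\]
Arguing as for~\eqref{eq:close}, we find that $(\tilde g^\eta)_\eta$ is Cauchy in $\Ld^1(U\times\Omega)$. Taking expectations, $\D(v^\eta)$ converges in $\Ld^1$, necessarily to $\D(\bar w(t))$. The limit of $\tilde g^\eta(x)$ thus belongs to $\Gc(\D(\bar w)(t,x))$ for almost all $x$, and by Fatou's lemma its total entropy is at most $L$. It is therefore equal to $\bar g(t)$. For bounded Lipschitz $\varphi$, item~(iii) now follows from~\eqref{eq:close} and the ergodic theorem, and it extends to all $\varphi\in C_b$.

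\step6 Proof of~(iv).\\
Items~(i) and~(iii) imply $\log\bar g_n(t)\in\Ld^1(U\times\Omega)$. For $\eta>0$, the quantities $\log(g_e(t)\vee\eta)$ are uniformly integrable by~(i), so by~(iii) the associated measures converge to $\E[\log(\bar g_n(t)\vee\eta)]$. Letting $\eta\downarrow0$, every limit point of the measures associated with $\log g_{(x,n)}(t)$ is at most $\E[\log\bar g_n(t)]$. The measures associated with $\log g_{(x,n)}(0)$ converge to $\E[\log\gamma_n]$, by~\eqref{eq:g0} and the bound on their squares. This gives the stated form of the limit points. Equation~\eqref{eq:balance} follows from~\eqref{eq:impulse} with $v_x=\frac1\e\varphi(\e x)$ and $\varphi\in C^\infty_c(U)^3$.\qed

\section{Two examples}
It remains to prove Propositions~\ref{prop:loss} and~\ref{prop:sharp}.

\begin{proof}[Proof of Proposition~\ref{prop:loss}]
We let the radii be constant on close-packed layers and independent from one layer to another. More precisely, let $\Omega=[1,2]^\Z$ with the product of uniform measures, let $\tau_x$ be the shift by $\frac1{\sqrt2}(x_1+x_2+x_3)\in\Z$, let $s$ be the coordinate at $0$, and let $\xi=0$. Then $g_e(0)=\gamma_e=s_e\in[2,4]$.

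The three directions $\frac1{\sqrt2}(e_i-e_j)$ are tangent to the layers and act trivially on $\Omega$. The three other ones are linearly independent and act as the unit shift. By ergodicity, $\Pc$ thus consists of the fields with zero tangential components and with centered transverse components. By Jensen's inequality, the cell problem is solved by
\[g_n^E=2s+[E]_n\quad\text{for tangential $n$},\qquad g_n^E=\big(1+\tfrac13[E]_n\big)\gamma_n\quad\text{for transverse $n$}.\]
The domain of $\bar\Phi$ is given by $[E]_n\ge-2$ for tangential $n$ and $[E]_n\ge-3$ for transverse $n$. If $\min_n[E]_n\ge-2$, a subgradient of $\bar\Phi$ at $E$ is
\[\Pi(E):=c_0\sum_n\pi_n([E]_n)\,n\otimes n,\]
where $\pi_n(a):=\log(1+\frac a3)$ for transverse $n$ and $\pi_n(a):=\E[\log(1+\frac a{2s})]$ for tangential $n$. The latter function is continuous on $[-2,\infty)$, with derivative $\frac12\log\frac{4+a}{2+a}$.

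Let $v(x):=-2\chi(|x|)x$, where $\chi$ is smooth, nonincreasing, equal to $1$ near $0$, and such that $v$ has compact support in $U$. Then $\D(v)\ge-2\operatorname{Id}$, with equality on some ball $B'$. The smooth nonnegative functions $d_n:=2+[\D(v)]_n$ satisfy $|\nabla d_n|\lesssim d_n^{1/2}$, so that $\Pi(\D(v))$ is of class $C^1$, with compact support in $U$. Given a tangential direction $n_0$ and a nonzero function $0\le\phi\in C^\infty_c(B')$, set
\[\Sigma:=\Pi(\D(v))-\phi\,n_0\otimes n_0,\qquad f:=-\Div(\Sigma).\]
As the constraint $[E]_{n_0}\ge-2$ is saturated on $B'$, the matrix $\Sigma(x)$ is a subgradient of $\bar\Phi$ at $\D(v)(x)$ for all $x$. Hence $\bar w(1)=v$. On $B'$, the gap $\bar g_{n_0}(1)=2s-2$ is uniformly distributed on $[0,2]$, so that $\E[\bar g_{n_0}(1)^{-1}]=\infty$. The first claim follows from Theorem~\ref{th:main}(iii). If all the $\mu_n$ vanished, then~\eqref{eq:balance} would give $n_0\cdot\nabla\phi=0$, which is impossible.
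\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Assume that~(i) and~(ii) hold for some $T>0$. Then $|X_x-x|\lesssim\delta/\e\to0$. The velocity $\dot X_x$ is the average of $u$ on $I_x$, and incompressibility gives $\int f(\e\cdot)\cdot u=0$. By the Poincar\'e inequality on unit balls and the Sobolev inequality,
\[\|\nabla u\|_{\Ld^2}^2=\e\Big(\sum_xf(\e x)\cdot\dot X_x-\sqrt2\int f(\e\cdot)\cdot u\Big)\lesssim_f\e\int_{B_{C/\e}}\big(|\nabla u|+\e|u|\big)\lesssim\e^{-\frac12}\|\nabla u\|_{\Ld^2}.\]
Hence $\|\nabla u\|_{\Ld^2}^2\lesssim_f\e^{-1}$. Integrating the energy identity in time, we find
\[\e^4\sum_xf(\e x)\cdot w_x(T)=\frac{\e^3}\delta\int_0^T\|\nabla u\|_{\Ld^2}^2\lesssim_f\frac{\e^2}\delta\to0,\]
so that $\int_Uf\cdot\bar w(T)=0$ and $\bar J_T(\bar w(T))\ge0$. On the other hand, $\bar\Phi(E)=O(|E|^2)$ near $0$ for the perfect crystal, so $\bar J_T(\alpha f)<0$ for small $\alpha>0$. This contradicts the minimality of $\bar w(T)$.
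\end{proof}

\end{document}
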